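\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\HL}{{\mathcal H}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Un}{\operatorname{U}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem*{Maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Not}{Notation}
\numberwithin{equation}{section}

\title[Regularity of the cohomology of $p$-groups]{Regularity of the cohomology of finite $p$-groups and $p$-adic analytic groups}
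\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime and let $G$ be a finite group or, more generally, a compact $p$-adic analytic group of dimension $d$. We show that the local cohomology of the algebra $H^*(G;\F_p)$ vanishes in total degree larger than $d$. For orientable $G$ we compute it in total degree $d$, in terms of the elementary abelian subgroups of $G$. The first statement extends Symonds' regularity theorem to analytic groups. The second determines exactly which finite groups satisfy Benson's strong regularity conjecture. The conjecture fails for every $p$, already for a group of order $p^8$ and nilpotency class $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and write $H^*(G)$ for the mod $p$ cohomology algebra of a group $G$. J.~F. Carlson showed in \cite{Carlson} that the $2$-groups of a given coclass produce only finitely many such algebras, and he conjectured the same for odd $p$. In \cite{DGG}, A. D\'iaz Ramos, O. Garaialde Oca\~na and J. Gonz\'alez-S\'anchez obtained finiteness for $p$-groups of class smaller than $p$ with a given number of generators, and they conjectured it for all $p$-groups of a given rank. Groups of any fixed class were treated in \cite{GG}. Finally P. Symonds \cite{Sym21} proved the rank conjecture, and with it the conjecture of Carlson.

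The general proof rests on a vanishing theorem. For a graded module $M$, let $\HL^{i,j}(M)$ be the part of degree $j$ of its $i$th local cohomology module, and let $\reg M$ be the largest value of $i+j$ with $\HL^{i,j}(M)\neq0$. D.~J. Benson conjectured in \cite{Ben04}, and Symonds proved in \cite{Sym10}, that $\reg H^*(G)=0$ for every finite group $G$. This is what bounds the degrees of the generators and relations of $H^*(G)$.

The theorem left two questions open. The first is what happens on the line $i+j=0$. Benson's \emph{strong regularity conjecture} \cite{Ben04,Ben08} predicts that, for a finite group $G$ of $p$-rank $r$,
\begin{equation}\label{eq:strong}
\HL^{i,-i}(H^*(G))=0\quad\text{for all } i<r.
\end{equation}
Equivalently, $H^*(G)$ should have a very strongly quasi-regular system of parameters. Benson proved this when the depth of $H^*(G)$ is at least $r-2$, and it has been verified by computer for all groups of order less than $256$ (see \cite{Green,GreenKing}). The second question concerns the pro-$p$ groups of finite rank, that is, the inverse limits of the groups in the rank conjecture. The argument of \cite{Sym10} uses smooth manifolds, and the lack of a regularity bound for virtual Poincar\'e duality pro-$p$ groups is pointed out in \cite[\S6]{Sym21}.

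In this paper we answer both questions. Say that two elementary abelian $p$-subgroups of $G$ of rank $i$ are \emph{adjacent} if they have conjugates whose intersection has rank at least $i-1$. Adjacency generates an equivalence relation on the subgroups of rank $i$. We call an equivalence class \emph{isolated} if all its members are maximal elementary abelian $p$-subgroups of $G$, and we put
\[
c_i(G)=\text{the number of isolated classes of rank } i.
\]

\begin{Maintheorem}
Let $G$ be a finite group (in which case $d=0$), a compact $p$-adic analytic group of dimension $d$, or any virtual Poincar\'e duality group of dimension $d$ in the sense of Definition \ref{def:vpd}. Then:
\begin{itemize}
\item[(a)] $\HL^{i,j}(H^*(G))=0$ whenever $i+j>d$.
\item[(b)] If $G$ is orientable, then $\dim \HL^{i,d-i}(H^*(G))=c_i(G)$ for all $i$. In particular, $\reg H^*(G)=d$.
\end{itemize}
\end{Maintheorem}

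Finite groups and pro-$p$ groups are always orientable. Thus a finite group satisfies \eqref{eq:strong} if and only if $c_i(G)=0$ for all $i<r$. We shall see that, for every $p$, a subgroup of index $p$ in the Heisenberg group over $\F_{p^3}$ violates this condition. For $p=2$ it has order $256$, which is the least possible by \cite{Green}. We also show that, up to a shift of the index, the numbers $c_i(G)$ can be prescribed arbitrarily among $p$-groups of class at most $2$.

For finite groups, part (a) is Symonds' theorem. Like his proof, ours combines Quillen's passage to elementary abelian groups \cite{Quillen} with Duflot's filtration \cite{Duflot}. The use of this filtration to compute local cohomology is developed by J.~C. Cameron in \cite{Cameron}. We apply it to equivariant homology, as C. Allday, M. Franz and V. Puppe do for torus actions in \cite{AFP}, so that no manifold is needed. There are two further ingredients. One is the calculation of the connecting maps of the filtration in top degree, which gives (b). The other is a finite complex that dominates the chains of a pro-$p$ group equivariantly; it comes from Serre's coinduction construction and Evens' tensor induction.

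\begin{Not}
We write $k=\F_p$, and all chains and cochains have coefficients in $k$. Cohomology of profinite groups is continuous. ``Elementary abelian'' means finite elementary abelian $p$-group, and the trivial group is allowed. Complexes are graded cohomologically, so that $j$-dimensional chains lie in degree $-j$. The $k$-dual of a complex $C$ is $C^\vee$, and $\mathbf D(kQ)$ is the derived category of $kQ$-modules.
\end{Not}

\section{Preliminaries}

\subsection{Local cohomology}
Let $R$ be a finitely generated connected graded-commutative $k$-algebra. Local cohomology of graded $R$-modules is taken with respect to the ideal of elements of positive degree. It can be computed over the even part of $R$, so signs in module structures play no role. We use the following standard facts (see \cite{BS}).
\begin{itemize}
\item[(L1)] If $R'\to R$ is a map of such algebras and an $R$-module $M$ is finitely generated over $R'$, then $M$ has naturally the same local cohomology over $R$ and over $R'$.
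\item[(L2)] Local cohomology commutes with direct limits and satisfies the K\"unneth formula.
\item[(L3)] If $M$ is finitely generated and $\HL^{a}(M)=0$ for all $a\leq i$, then $M$ has no non-zero submodule of Krull dimension at most $i$.
\end{itemize}

Let $E$ be elementary abelian of rank $i$. Then $\HL^a(H^*(E))=0$ for $a\neq i$. The module $\HL^i(H^*(E))$ vanishes in degrees above $-i$, and it is one-dimensional in degree $-i$. The group $\Aut(E)$ acts trivially on this line. For $p=2$ this is clear. For odd $p$ the line is spanned by $x_1\cdots x_i/(y_1\cdots y_i)$, where the $x_a$ form a basis of $H^1(E)$ and $y_a=\beta x_a$, and the two determinants cancel. Hence we can choose generators
\[
t_E\in\HL^{i,-i}(H^*(E))
\]
that are preserved by all isomorphisms between elementary abelian groups. Recall also that the transfer to $E$ from a proper subgroup is zero, because restriction to that subgroup is surjective.

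\begin{Lem}\label{lem:cone}
Let $E$ be elementary abelian of rank $i\geq1$ and let $E_0$ be a subgroup of index $p$. Let $C$ be the complex $k[E/E_0]\to k$, given by the augmentation and placed in degrees $-1$ and $0$. There is an exact sequence
\[
0\to H^*(E)\to H^*(E;C)\to H^{*+1}(E_0)\to0.
\]
Its connecting map in local cohomology sends $t_{E_0}$ to $\lambda_it_E$, where $\lambda_i\in k^\times$ depends only on $i$.
\end{Lem}

\begin{proof}
The sequence is exact because the transfer vanishes. For degree reasons $t_{E_0}$ is sent to a multiple $\lambda_it_E$. The scalar depends only on $i$, since all pairs $(E,E_0)$ with $E$ of rank $i$ are isomorphic. To see that $\lambda_i\neq0$ it is enough to show that $\HL^{i,-i}(H^*(E;C))=0$.

Write $E=E_0\times\Z/p$. Then $H^*(E;C)=H^*(E_0)\otimes M$, where $M=H^{*+1}(\Z/p;I)$ and $I$ is the augmentation ideal. The norm annihilates $I$, so $M$ is the part of the Tate cohomology $\widehat H^*(\Z/p)$ in degrees at least $-1$. Inverting a periodicity generator in $M$ gives $\widehat H^*(\Z/p)$. Hence $\HL^0(M)=0$, and $\HL^1(M)=\widehat H^*(\Z/p)/M$ lies in degrees at most $-2$. Now apply (L2).
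\end{proof}

\subsection{Cohomology with coefficients in chains}
Let $Q$ be a finite group and let $(X,A)$ be a finite-dimensional $Q$-CW pair. We put
\[
D_Q(X,A)=H^*(Q;C_*(X,A)),\qquad T^i_Q(X)=\HL^{i,-i}(D_Q(X)).
\]
The functor $D_Q$ is covariant and homotopy invariant, and it has long exact sequences of pairs. If $X$ is finite, then $D_Q(X,A)$ is finitely generated over $H^*(Q)$ by the Evens--Venkov theorem. We need two more properties.
\begin{itemize}
\item[(D1)] For $H\leq Q$, Shapiro's lemma gives $D_Q(Q\times_HX)\cong D_H(X)$. In particular $D_Q(Q/H)\cong H^*(H)$. For $H\leq K$, the projection $Q/H\to Q/K$ induces the transfer.
\item[(D2)] If $N\unlhd Q$ acts freely on $X$, there is a natural isomorphism of $H^*(Q/N)$-modules $D_Q(X)\cong D_{Q/N}(X/N)$. For $X=Q/H$ it is the isomorphism $H^*(H)\cong H^*(HN/N)$.
\end{itemize}
For (D2), note that $C_*(X)$ is a bounded complex of injective $kN$-modules and that the norm identifies $C_*(X/N)$ with $C_*(X)^N$.

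\subsection{Virtual Poincar\'e duality groups}

\begin{Defi}\label{def:vpd}
A \emph{virtual Poincar\'e duality group of dimension $d$} is either
\begin{enumerate}
\item a profinite group $G$ with an open normal subgroup $U$ that is a Poincar\'e duality pro-$p$ group of dimension $d$, or
\item a discrete group $G$ with a normal subgroup $U$ of finite index that is an orientable Poincar\'e duality group of dimension $d$.
\end{enumerate}
We say that $G$ is \emph{orientable} if it acts trivially on $H^d(U)\cong k$.
\end{Defi}

In both cases $U$ is torsion-free of cohomological dimension $d$, and $H^*(U)$ is a finite-dimensional Poincar\'e duality algebra (see \cite{Serre,Brown}). Finite groups are the case $U=1$. By Lazard's theorem \cite{Lazard}, compact $p$-adic analytic groups of dimension $d$ are of type (1), with $U$ any uniform open normal subgroup. They include the pro-$p$ groups of finite rank \cite{DDMS}.

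Put $Q=G/U$. Let $\Lambda$ be the complex of $U$-invariant (continuous) homogeneous cochains $G^{n+1}\to k$, and let $B=\Lambda^\vee$. These are complexes of $kQ$-modules. We have $H^*(\Lambda)=H^*(U)$ and $H^*(Q;\Lambda)=H^*(G)$. In particular, $H^*(G)$ is finite over $H^*(Q)$.

\begin{Lem}\label{lem:duality}
If $G$ is orientable, then for all $i$ and $j$,
\[
\HL^{i,j}(H^*(G))\cong\HL^{i,j-d}(H^*(Q;B)).
\]
\end{Lem}

\begin{proof}
The cup product and the projection onto the top cohomology group give a morphism $\Lambda\otimes\Lambda\to k[-d]$ in $\mathbf D(kQ)$. Its adjoint $\Lambda\to B[-d]$ is an isomorphism, by Poincar\'e duality for $U$. Apply $H^*(Q;-)$ and (L1).
\end{proof}

\section{Actions on finite complexes}

In this section we compute $T^i_Q(X)$. We begin by describing the answer.

\begin{Defi}\label{def:P}
Let $\Gamma$ be a discrete group and let $X$ be a $\Gamma$-CW complex. A \emph{pair of rank $i$} is a pair $(E,x)$, where $E\leq\Gamma$ is elementary abelian of rank $i$ and $x\in X^E$. Let $P^i_\Gamma(X)$ be the $k$-vector space generated by the pairs of rank $i$, subject to the following relations.
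\begin{itemize}
\item[(R1)] $(E,x)=(gEg^{-1},gx)$ for all $g\in\Gamma$.
\item[(R2)] $(E,x)=(E',x')$ if there is a subgroup $E_0$, of index at most $p$ in both $E$ and $E'$, such that $x$ and $x'$ are joined by a path in $X^{E_0}$.
\item[(R3)] $(E,x)=0$ if $E$ is properly contained in an elementary abelian subgroup that fixes $x$.
\end{itemize}
\end{Defi}

There is a version without a space. Let $\E$ be a set of elementary abelian subgroups of a group, closed under conjugation and under taking subgroups. Let $P^i(\E)$ be generated by the members of $\E$ of rank $i$, where adjacent members are identified and members that are not maximal in $\E$ are set to zero. We write $P^i(G)$ when $\E$ consists of all elementary abelian subgroups of $G$. The isolated classes form a basis of this space, so $\dim P^i(G)=c_i(G)$.

\begin{Lem}\label{lem:P}
Let $X$ be a $\Gamma$-CW complex.
\begin{itemize}
\item[(a)] Let $\E$ be the set of elementary abelian subgroups that fix a point of $X$. If $X^E$ is connected for all $E\in\E$, then $P^i_\Gamma(X)\cong P^i(\E)$.
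\item[(b)] If $N\unlhd\Gamma$ acts freely on $X$, then $P^i_\Gamma(X)\to P^i_{\Gamma/N}(X/N)$ is an isomorphism.
\end{itemize}
\end{Lem}

\begin{proof}
In (a), relation (R2) shows that $(E,x)$ does not depend on $x$, and the remaining relations are those of $P^i(\E)$.

In (b), the stabilizer of $x\in X$ maps isomorphically onto the stabilizer of its image in $X/N$. So the pairs for $X/N$ are the $N$-orbits of pairs for $X$, and the relations (R1) and (R3) correspond. Suppose that $E_0$ fixes $x$, and take a path in $X/N$ that starts at the image of $x$ and is fixed by the image of $E_0$. By uniqueness of path lifting, its lift starting at $x$ lies in $X^{E_0}$. So the relations (R2) correspond too.
\end{proof}

Now let $Q$ be a finite group. A pair $(E,x)$ of rank $i$ defines a $Q$-map $Q/E\to X$, and so a map $H^*(E)\to D_Q(X)$. Let $[E,x]\in T^i_Q(X)$ be the image of $t_E$.

Suppose that $E_0$ has index $p$ in two elementary abelian subgroups $E$ and $E'$ of rank $i$, which may be equal. Let $J$ be the double mapping cylinder of $Q/E\leftarrow Q/E_0\to Q/E'$. Since the transfers vanish, there is an exact sequence
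\[
0\to H^*(E)\oplus H^*(E')\to D_Q(J)\to H^{*+1}(E_0)\to0.
\]
The chain complex of $J$ relative to one of its ends is induced from the complex of Lemma \ref{lem:cone}, and the differential has opposite signs at the two ends. Hence the connecting map in local cohomology satisfies
\begin{equation}\label{eq:J}
\partial(t_{E_0})=\lambda_i\,(t_E,-t_{E'}),\qquad\lambda_i\neq0.
\end{equation}

\begin{Lem}\label{lem:theta}
The rule $(E,x)\mapsto[E,x]$ defines a natural linear map $\theta\colon P^i_Q(X)\to T^i_Q(X)$.
\end{Lem}

\begin{proof}
Relation (R1) holds because the classes $t_E$ are preserved by isomorphisms. Relation (R3) holds because the transfer to a larger elementary abelian group is zero. If $E_0=E=E'$, then (R2) is homotopy invariance. Otherwise the path in (R2) defines a $Q$-map $J\to X$, and \eqref{eq:J} shows that $(t_E,-t_{E'})$ maps to zero in $T^i_Q(J)$.
\end{proof}

\begin{Prop}\label{prop:elab}
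Let $S$ be an elementary abelian group and let $W$ be a finite $S$-CW complex. Then $\HL^{i,j}(D_S(W))=0$ for $i+j>0$, and $\theta\colon P^i_S(W)\to T^i_S(W)$ is an isomorphism for all $i$.
\end{Prop}

\begin{proof}
We drop $S$ from the notation. Let $W_i$ be the subcomplex of points whose stabilizer has rank at least $i$, and put $L_i=D(W_i,W_{i+1})$.

\emph{Step 1: the filtration.} The complex $C_*(W_i,W_{i+1})$ is the direct sum of the complexes $C_*(W^E,W^E\cap W_{i+1})$, where $E$ runs over the subgroups of rank $i$. For each $E$ choose a complement $S'$ in $S$. On the summand of $E$, the group $E$ acts trivially and $S'$ acts freely. Therefore, naturally in $W$,
\begin{equation}\label{eq:L}
L_i\cong\bigoplus_{\rk E=i}H^*(E)\otimes H_*\big(W^E/S,\,(W^E\cap W_{i+1})/S\big).
\end{equation}
The second factors are finite-dimensional and lie in degrees at most $0$. So $L_i$ has Krull dimension at most $i$. By (L1), its local cohomology is concentrated in $\HL^i$ and is obtained by replacing $H^*(E)$ with $\HL^i(H^*(E))$ in \eqref{eq:L}. In particular, it lies in degrees at most $-i$.

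We claim that the sequences
\begin{equation}\label{eq:ses}
0\to D(W_{i+1})\to D(W_i)\to L_i\to0
\end{equation}
are exact. By downward induction, $D(W_{i+1})$ has a finite filtration whose quotients are the $L_a$ with $a>i$. So its local cohomology modules of index at most $i$ vanish. By (L3), the boundary map $L_i\to D(W_{i+1})$ is zero, and the claim follows. The long exact sequences of \eqref{eq:ses} now give $\HL^{a,j}(D(W_i))=0$ for $a+j>0$ and all $i$. The case $i=0$ is the first assertion.

\emph{Step 2: generators.} Both $\HL^{i}(D(W_{i+1}))$ and $\HL^{i+1,-i}(D(W_{i+1}))$ are zero, so $T^i(W_i)\cong\HL^{i,-i}(L_i)$. By \eqref{eq:L}, this space has a basis indexed by the couples $(E,K)$, where $E$ has rank $i$ and $K$ is a component of $W^E/S$ that does not meet $W_{i+1}/S$. The class $[E,x]\in T^i(W_i)$ is the basis element of the component below $x$ if that component misses $W_{i+1}/S$, and it is zero otherwise. In the latter case $(E,x)=0$ in $P^i(W)$, by (R1)--(R3). Hence there is a linear map
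\[
\psi\colon T^i(W_i)\to P^i(W)\quad\text{with}\quad\psi[E,x]=(E,x)
\]
for all pairs of rank $i$. For $i=0$ we have $W_i=W$, and $\psi$ is inverse to $\theta$. So assume that $i\geq1$.

The modules $L_a$ with $a\leq i-2$ have no local cohomology of index $i-1$ or $i$. Thus $T^i(W_{i-1})\cong T^i(W)$, and \eqref{eq:ses} gives an exact sequence
\[
\HL^{i-1,-i}(L_{i-1})\xrightarrow{\ \partial\ }T^i(W_i)\longrightarrow T^i(W)\longrightarrow0.
\]
It follows that $\theta$ is surjective. It remains to show that $\psi\partial=0$, for then $\psi$ induces a left inverse of $\theta$.

\emph{Step 3: relations.} By \eqref{eq:L}, the source of $\partial$ is a direct sum indexed by the subgroups $E_0$ of rank $i-1$ and the components $K$ of $W^{E_0}/S$. Let $\widetilde K\subseteq W_{i-1}$ be the preimage of $K$, and put $K'=(\widetilde K\cap W_i)/S$.

If $K'$ is empty, then $\partial$ vanishes on the summand of $K$. This follows from naturality for the inclusion $\widetilde K\to W$, since $\widetilde K_i$ is empty.

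If $K'$ is not empty, then $H_0(K,K')=0$, and the summand of $K$ is $t_{E_0}\otimes H_1(K,K')$. The space $H_1(K,K')$ is spanned by the classes of edge paths $\gamma$ with both ends in $K'$. Lift such a path to $W^{E_0}$, and let $x,x'\in W_i$ be the ends of the lift. Choose subgroups $E,E'$ of rank $i$ that contain $E_0$ and fix $x,x'$ respectively. The lifted path defines an $S$-map $J\to W$. Here $J_{i-1}=J$ and $J_i=S/E\sqcup S/E'$, and a generator of $H_1(J/S,J_i/S)$ is sent to the class of $\gamma$. By naturality and \eqref{eq:J}, the element $\partial(t_{E_0}\otimes\gamma)$ is a multiple of $[E,x]-[E',x']$. By (R2), it is killed by $\psi$.
\end{proof}

\begin{Thm}\label{thm:complex}
Let $Q$ be a finite group and let $X$ be a finite-dimensional $Q$-CW complex. Then $\HL^{i,j}(D_Q(X))=0$ for $i+j>0$, and $\theta\colon P^i_Q(X)\to T^i_Q(X)$ is an isomorphism for all $i$.
\end{Thm}

\begin{proof}
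As $Q$ is finite and $X$ is finite-dimensional, $D_Q(X)$ is the direct limit of its values on the finite $Q$-subcomplexes of $X$. The same is true of $P^i_Q(X)$. By (L2) we may assume that $X$ is finite.

Embed $Q$ in a unitary group $\Un(n)$. Let $S\leq\Un(n)$ be the group of diagonal matrices $s$ with $s^p=1$, and put $F=\Un(n)/S$. Let $Q\times S$ act on $Z=X\times\Un(n)$ by $(g,s)(x,u)=(gx,gus^{-1})$. By equivariant triangulation \cite{Illman}, $Z$ is a finite $(Q\times S)$-CW complex. Both $Q$ and $S$ act freely on it, and $Z/S=X\times F$. Put $W=Z/Q$. By (D2),
\[
D_Q(X\times F)\cong D_{Q\times S}(Z)\cong D_S(W).
\]
By (L1), these three modules have the same local cohomology. By (D2) and Lemma \ref{lem:P}(b), the corresponding spaces $P^i$ are also identified, compatibly with $\theta$. Thus Proposition \ref{prop:elab} gives both assertions for the $Q$-complex $X\times F$.

The restriction $H^*(BS)=H^*_{\Un(n)}(F)\to H^*(F)$ is surjective \cite[\S6]{Quillen}, and it factors through $H^*_Q(F)$. Lift a homogeneous basis of $H^*(F)$ to $H^*_Q(F)$, starting with $1$. This gives an isomorphism $\bigoplus_ak[-d_a]\to C^*(F)$ in $\mathbf D(kQ)$. Since $F$ is connected, $d_0=0$ and $d_a>0$ for $a\neq0$. Dualizing and tensoring with $C_*(X)$, we obtain
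\[
\HL^{i,j}(D_Q(X\times F))\cong\bigoplus_a\HL^{i,j+d_a}(D_Q(X)),
\]
and the projection onto the summand $a=0$ is induced by $X\times F\to X$. The vanishing statement for $X$ follows. It implies in turn that $T^i_Q(X\times F)\to T^i_Q(X)$ is an isomorphism. So the composite
\[
P^i_Q(X\times F)\longrightarrow P^i_Q(X)\xrightarrow{\ \theta\ }T^i_Q(X)
\]
is an isomorphism. Every elementary abelian subgroup of $Q$ is conjugate in $\Un(n)$ to a subgroup of $S$, so it fixes a point of $F$. Hence the first map is surjective, and $\theta$ is an isomorphism.
\end{proof}

\section{Approximation arguments}

Throughout this section $G$ is a profinite group as in Definition \ref{def:vpd}(1), and $U$, $Q$, $\Lambda$ and $B$ are as in Section 2. We shall exhibit $B$ as a retract of the chain complex of a finite $Q$-complex.

The letters $N$, $N_0$, $N'$ denote open normal subgroups of $G$ contained in $U$. We put $G_N=G/N$ and $U_N=U/N$. For a bounded above complex $C$ of $kG_N$-modules, put
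\[
C_{hU_N}=k\otimes^{\mathbf L}_{kU_N}C\in\mathbf D(kQ),\qquad B_N=k_{hU_N}.
\]
For $N'\leq N$ there is a natural morphism $C_{hU_{N'}}\to C_{hU_N}$. Let $\Lambda_N\subseteq\Lambda$ be the subcomplex of cochains inflated from $G_N$. The bar resolution identifies $B_N$ with $\Lambda_N^\vee$, so we have compatible morphisms $\kappa_N\colon B\to B_N$.

Let $\E_N$ be the set of elementary abelian subgroups $H\leq G_N$ with $H\cap U_N=1$. We identify each $H\in\E_N$ with its image in $Q$. If $C$ is replaced by a projective resolution, the projection $C\to C_{hU_N}$ is $H$-equivariant. By adjunction it gives a morphism
\[
\tau_{H,C}\colon\Ind_H^QC\to C_{hU_N},
\]
which is natural in $C$ and compatible with changing $N$. We write $\tau_H\colon k[Q/H]\to B_N$ for $\tau_{H,k}$.

Since $U$ is torsion-free, an elementary abelian subgroup $E\leq G$ maps isomorphically onto a member $E_N$ of $\E_N$. The dual of the restriction of cochains from $G$ to $E$ gives a morphism $\tau_E\colon k[Q/E]\to B$, and $\kappa_N\tau_E=\tau_{E_N}$ for all $N$. If $E$ has rank $i$, we let
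\[
[E]\in\HL^{i,-i}(H^*(Q;B))
\]
be the image of $t_E$ under $\tau_E$.

\begin{Lem}\label{lem:choice}
There exist $N\leq N_0$ with the following properties.
\begin{itemize}
\item[(a)] There is a morphism $\rho_0\colon B_{N_0}\to B$ in $\mathbf D(kQ)$ with $\rho_0\kappa_{N_0}=\id$.
\item[(b)] Two elementary abelian subgroups of $G$ are conjugate if their images in $G_{N_0}$ are conjugate.
\item[(c)] For each $H\in\E_N$, the image of $H$ in $G_{N_0}$ is $E_{N_0}$ for some elementary abelian subgroup $E$ of $G$.
\end{itemize}
\end{Lem}

\begin{proof}
The cohomology of $\Lambda$ is finite-dimensional. So there is a quasi-isomorphism $P\to\Lambda$, where $P$ is a bounded above complex of finitely generated projective $kQ$-modules. Since $\Lambda$ is zero in negative degrees, the image of $P$ is finite-dimensional. It therefore lies in $\Lambda_{N_0}$ for every sufficiently small $N_0$. Then $\Lambda_{N_0}\to\Lambda$ has a section in $\mathbf D(kQ)$, and dualizing gives (a).

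The algebra $H^*(G)$ is finitely generated, so $G$ has finitely many conjugacy classes of elementary abelian subgroups (see \cite{Quillen} and \cite{Henn}). By compactness, two finite subgroups that are not conjugate in $G$ are not conjugate in some finite quotient. Hence (b) also holds for every sufficiently small $N_0$.

Fix $N_0$ satisfying (a) and (b). The finite sets $\E_N$ form an inverse system, and its limit is the set of elementary abelian subgroups of $G$. As the sets are finite, the image of the limit in $\E_{N_0}$ equals the image of $\E_N$ for some $N$. This is (c).
\end{proof}

\begin{Lem}\label{lem:Z}
For every $N$ there is a finite $G_N$-CW complex $Z$ such that:
\begin{itemize}
\item[(a)] $U_N$ acts freely on $Z$;
\item[(b)] $Z^H$ is non-empty and connected for every $H\in\E_N$;
\item[(c)] for some $N'\leq N$, the augmentation $C_*(Z)\to k$ has a section $s$ in $\mathbf D(kG_{N'})$.
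\end{itemize}
\end{Lem}

\begin{proof}
Let $Y$ be the join of $d+2$ copies of $U_N$. It is a connected finite simplicial complex on which $U_N$ acts freely, and its reduced homology is concentrated in dimension $d+1$. Put
\[
Z=\Map_{U_N}(G_N,Y)\cong Y^{|Q|}.
\]
The group $G_N$ permutes the product cells of $Z$, and barycentric subdivision makes $Z$ a $G_N$-CW complex. Evaluation at $1$ is a $U_N$-map $Z\to Y$, which gives (a). If $H\in\E_N$, then $G_N/H$ is a free $U_N$-set. So $Z^H=\Map_{U_N}(G_N/H,Y)$ is a power of $Y$, which gives (b).

The obstruction to lifting $1\in H^0(U;k)$ to $H^0(U;C_*(Y))$ lies in $H^{d+2}(U;H_{d+1}(Y))$. This group is zero, since $U$ has cohomological dimension $d$. A lift is inflated from $U_{N'}$ for some $N'\leq N$. It is represented by a $U_{N'}$-chain map $P\to C_*(Y)$ that preserves augmentations, where $P$ is a projective resolution of $k$ over $kU_{N'}$. Tensor induction from $U_{N'}$ to $G_{N'}$ (see \cite[Chapter 5]{Evens}) turns it into a $G_{N'}$-chain map
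\[
P^{\otimes|Q|}\to C_*(Y)^{\otimes|Q|}\simeq C_*(Z)
\]
that again preserves augmentations. By the K\"unneth formula, the augmentation $P^{\otimes|Q|}\to k$ is a quasi-isomorphism. This proves (c).
\end{proof}

\begin{Thm}\label{thm:profinite}
We have $\HL^{i,j}(H^*(Q;B))=0$ for $i+j>0$. Moreover, the rule $E\mapsto[E]$ defines an isomorphism
\[
P^i(G)\cong\HL^{i,-i}(H^*(Q;B)).
\]
\end{Thm}

\begin{proof}
Take $N\leq N_0$ as in Lemma \ref{lem:choice}, and take $Z$, $N'$ and $s$ as in Lemma \ref{lem:Z}. Then $X=Z/U_N$ is a finite $Q$-CW complex, and $C_*(X)\cong C_*(Z)_{hU_N}$. Consider the morphisms
\begin{align*}
\sigma&\colon B\xrightarrow{\kappa_{N'}}B_{N'}\xrightarrow{\ s\ }C_*(Z)_{hU_{N'}}\longrightarrow C_*(X),\\
\rho&\colon C_*(X)\longrightarrow B_N\longrightarrow B_{N_0}\xrightarrow{\rho_0}B,
\end{align*}
where $C_*(X)\to B_N$ is induced by the augmentation of $C_*(Z)$. Since $s$ is a section of the augmentation, $\rho\sigma=\rho_0\kappa_{N_0}=\id$. So $H^*(Q;B)$ is a direct summand of $D_Q(X)$, and the vanishing statement follows from Theorem \ref{thm:complex}.

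By Lemma \ref{lem:P} and Theorem \ref{thm:complex}, there is an isomorphism
\[
\theta\colon P^i(\E_N)\to T^i_Q(X),\qquad\theta(H)=[H,\bar z],
\]
where $z$ is any point of $Z^H$ and $\bar z$ is its image in $X$. We compute the effect of $\rho$ and $\sigma$ on these classes.

Let $H\in\E_N$, and let $E\leq G$ be an elementary abelian subgroup with the same image as $H$ in $G_{N_0}$. The point $z$ gives an $H$-equivariant section of the augmentation of $C_*(Z)$. By naturality of $\tau_{H,C}$, the composite $k[Q/H]\to C_*(X)\to B_N$ defined by $\bar z$ is $\tau_H$. Its composite with $B_N\to B_{N_0}$ is $\tau_{E_{N_0}}=\kappa_{N_0}\tau_E$. Hence
\begin{equation}\label{eq:rho}
\rho_*\theta(H)=[E].
\end{equation}

Next, let $E\leq G$ be elementary abelian of rank $i$. By naturality again, $\sigma\tau_E$ is the composite
\[
k[Q/E]\xrightarrow{\ \Ind(s)\ }\Ind_E^QC_*(Z)\longrightarrow C_*(X),
\]
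where the second map is induced by $Q\times_EZ\to X$. Apply Theorem \ref{thm:complex} to the group $E$ acting on $Z$. Since $Z^E$ is non-empty and connected, $T^i_E(Z)$ is spanned by the single class $[E,z]$, and the augmentation sends this class to $t_E$. As $s$ is a section, $s_*(t_E)=[E,z]$. Hence
\begin{equation}\label{eq:sigma}
\sigma_*[E]=\theta(E_N).
\end{equation}

The rule $E\mapsto E_N$ preserves adjacency and proper inclusions, so it defines a linear map $\alpha\colon P^i(G)\to P^i(\E_N)$. By \eqref{eq:rho}, $[E]=\rho_*\theta\alpha(E)$. So $E\mapsto[E]$ is well defined on $P^i(G)$. It is surjective by \eqref{eq:rho} and Lemma \ref{lem:choice}(c), because $\rho_*$ and $\theta$ are surjective. By \eqref{eq:sigma}, it is injective as soon as $\alpha$ is injective.

For $H\in\E_N$, let $f(H)$ be the conjugacy class of an elementary abelian subgroup $E\leq G$ with the same image as $H$ in $G_{N_0}$. By Lemma \ref{lem:choice}(b) and (c), this class exists, is unique, and depends only on the conjugacy class of $H$. If $H_1\leq H$, then $f(H_1)$ is the class of a subgroup of $E$ of the same order as $H_1$. Therefore $f$ sends adjacent members of $\E_N$ to adjacent subgroups of $G$, and non-maximal members to non-maximal subgroups. So it induces a linear map $P^i(\E_N)\to P^i(G)$. This map is a left inverse of $\alpha$.
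\end{proof}

\section{Main result and further work}

We can now prove the theorem stated in the introduction and draw its consequences.

\begin{Thm}\label{thm:main}
Let $G$ be a virtual Poincar\'e duality group of dimension $d$. Then $\HL^{i,j}(H^*(G))=0$ for $i+j>d$. If $G$ is orientable, then $\dim\HL^{i,d-i}(H^*(G))=c_i(G)$ for all $i$, and $\reg H^*(G)=d$.
\end{Thm}

\begin{proof}
The kernel $G^+$ of the action of $G$ on $H^d(U)$ is orientable, and its index divides $p-1$. By the transfer, $H^*(G)$ is a direct summand of $H^*(G^+)$ as an $H^*(G)$-module. So we may assume that $G$ is orientable. By Lemma \ref{lem:duality}, it is enough to show that $\HL^{i,j}(H^*(Q;B))$ is zero for $i+j>0$ and is isomorphic to $P^i(G)$ for $i+j=0$.

If $G$ is profinite, this is Theorem \ref{thm:profinite}. (For finite $G$ it is already Theorem \ref{thm:complex}, with $X$ a point.)

If $G$ is discrete, then by a theorem of Serre there is a finite-dimensional contractible $G$-CW complex $\widetilde X$ with finite stabilizers \cite[VIII.11]{Brown}. The group $U$ acts freely on it. Put $X=\widetilde X/U$. Then $C^*(X)\cong\Lambda$ in $\mathbf D(kQ)$, and so $C_*(X)\cong B$, because the homology is finite-dimensional. By Smith theory, $\widetilde X^E$ is non-empty and connected for every elementary abelian $E\leq G$. Thus $P^i_Q(X)\cong P^i(G)$ by Lemma \ref{lem:P}, and Theorem \ref{thm:complex} applies.

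Finally, elementary abelian subgroups embed in $Q$, so there is a largest rank $r$. Every class of rank $r$ is isolated. Hence $c_r(G)\geq1$ and $\reg H^*(G)=d$.
\end{proof}

As in \cite{Sym10}, the vanishing statement bounds the degrees of generators.

\begin{Cor}
Let $G$ be a compact $p$-adic analytic group of dimension $d$. Suppose that $H^*(G)$ is finite over the subalgebra generated by homogeneous elements $\zeta_1,\dots,\zeta_m$ of positive even degree. Then it is generated as a module over this subalgebra in degrees at most $d+\sum_a(|\zeta_a|-1)$.
\end{Cor}

\begin{proof}
Put $M=H^*(G)$ and let $K_*$ be the Koszul complex on the $\zeta_a$ over a polynomial ring. The homology of $K_*\otimes M$ has finite length, so it does not change when $M$ is replaced by its local cohomology complex. Hence $M/(\zeta_1,\dots,\zeta_m)M$ has a filtration whose factors are subquotients of the modules $K_i\otimes\HL^i(M)$. By Theorem \ref{thm:main}, the degrees in such a module are at most $d-i$ plus a sum of $i$ of the numbers $|\zeta_a|$.
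\end{proof}

We turn to the strong regularity conjecture.

\begin{Cor}\label{cor:strong}
A finite group $G$ of $p$-rank $r$ satisfies \eqref{eq:strong} if and only if it has no isolated class of rank smaller than $r$. In particular, \eqref{eq:strong} holds if all maximal elementary abelian subgroups of $G$ have the same rank. For every $p$, it fails for a group of order $p^8$ and class $2$.
\end{Cor}

\begin{proof}
Only the last statement needs proof. Let $A$ be a two-dimensional $\F_p$-subspace of $\F_{p^3}$, and put
\[
G=\left\{\begin{pmatrix}1&a&c\\0&1&b\\0&0&1\end{pmatrix}\ \middle|\ a\in A,\ b,c\in\F_{p^3}\right\}.
\]
The subgroup given by $a=0$ is elementary abelian of rank $6$, so $r\geq6$. The subgroup $V$ given by $b=0$ is normal and elementary abelian of rank $5$. The centralizer in $G$ of any element of $V$ with $a\neq0$ is $V$. The elements of $V$ with $a=0$ form a subgroup of rank $3$, so every subgroup of $V$ of rank at least $4$ contains an element with $a\neq0$. Therefore $V$ is maximal, and it is adjacent only to itself. Thus $c_5(G)\geq1$ and $\HL^{5,-5}(H^*(G))\neq0$.
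\end{proof}

\begin{Rem}
This example can be checked without Theorem \ref{thm:main}. Put $M=H^*(V)$ and $\Gamma=G/V$. The transfer to $H^*(G)$ followed by the restriction to $V$ is the norm $M\to M_\Gamma\to M^\Gamma$. The kernel and cokernel of $M_\Gamma\to M^\Gamma$ are supported on the locus where $\Gamma$ does not act freely on the variety of $V$, and this locus has dimension $3$. So $\HL^5(M)_\Gamma\cong\HL^5(M_\Gamma)\cong\HL^5(M^\Gamma)$. The class $t_V$ is non-zero in these coinvariants, so its image in $\HL^{5,-5}(H^*(G))$ is non-zero. The same isomorphism, for polynomial rings and groups without transvections, appears in the work of K. Goel, J. Jeffries and A.~K. Singh \cite{GJS}.
\end{Rem}

The failure can be as extensive as we like, even for groups of class smaller than $p$ when $p$ is odd.

\begin{Cor}
Let $n_2,\dots,n_m$ be non-negative integers, not all zero. There are an integer $z\geq0$ and a finite $p$-group $G$ of class at most $2$, and of exponent $p$ if $p$ is odd, such that
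\[
\dim\HL^{z+e,-(z+e)}(H^*(G))=n_e\quad\text{for }2\leq e\leq m,
\]
and $\HL^{i,-i}(H^*(G))=0$ for all other $i$.
\end{Cor}

\begin{proof}
Take $k$-vector spaces $A_1,\dots,A_t$, of which exactly $n_e$ have dimension $e$ and none has dimension below $2$ or above $m$. Put $A=\bigoplus_jA_j$, $C=\bigoplus_{j<l}A_j\otimes A_l$ and $z=\dim C$. Let $G$ be the set $A\times C$ with the product
\[
(a,u)(b,v)=\Big(a+b,\ u+v+\sum_{j<l}a_j\otimes b_l\Big).
\]
This group has the required class and exponent. The subgroup $C$ is central, and the subgroups $V_j=A_j\times C$ are normal and elementary abelian.

The elements $(a,u)$ and $(b,v)$ commute if and only if $a\wedge b\in\bigoplus_j\bigwedge^2A_j$. The rank of an alternating tensor is additive over this direct sum. So if $a$ and $b$ are linearly independent, they must lie in a single $A_j$. Consequently, an elementary abelian subgroup whose image in $A$ has rank at least $2$ lies in some $V_j$.

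The maximal elementary abelian subgroups contain $C$ properly. So they are the $V_j$ and possibly some subgroups of rank $z+1$. The latter are adjacent to the non-maximal subgroups of $V_1$ of rank $z+1$ that contain $C$, so their classes are not isolated. A subgroup adjacent to $V_j$ has rank at least $z+2$, and hence lies in some $V_l$. It meets $V_j$ in a subgroup of rank at least $z+1$, so $l=j$ and it equals $V_j$. The isolated classes are therefore the singletons $\{V_j\}$, and Theorem \ref{thm:main} gives the result.
\end{proof}

By Quillen's stratification \cite{Quillen}, $c_r(G)$ counts the connected components of the graph whose vertices are the components of largest dimension of the variety of $H^*(G)$, two of them being joined when they meet in codimension one. This is the graph that M. Hochster and C. Huneke \cite{HH} use to decompose canonical modules. Theorem \ref{thm:main} shows that, for group cohomology, a count of this kind governs the top degree of every local cohomology module.

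The numbers $c_i$ are also defined for $p$-compact groups, by means of conjugacy classes of monomorphisms from elementary abelian groups. Our method does not reach these, because Lemma \ref{lem:Z} relies on finite quotient groups. For compact Lie groups the vanishing statement below is part of \cite{Sym10}, and we expect the whole picture to persist.

\begin{Conj}
Let $X$ be a connected $p$-compact group of dimension $\delta$. Then $\HL^{i,j}(H^*(BX))$ is zero for $i+j>-\delta$, and it has dimension $c_i(X)$ for $i+j=-\delta$.
\end{Conj}

\end{document}
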